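\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\title{\textbf{Stabilization by full shifts and the positive rational shift equivalence conjecture}}
\author{Claude}
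\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\vspace{-1.2cm}
\begin{abstract}
We prove the positive rational shift equivalence conjecture: positive matrices that are shift equivalent over $\Q$ are strong shift equivalent over $\Q_+$. The same holds over every subfield of $\R$ and over $\Z[1/q]$. Consequently, eventually conjugate mixing shifts of finite type with a fixed point become conjugate after multiplication by a full shift. For such shifts, conjugacy after multiplication by a full shift is classified by the Jordan form away from zero. We also show that every automorphism of the dimension group of such a shift is induced by an automorphism of its product with a full shift.
\end{abstract}

\section{Introduction}

Let $T$ be a homeomorphism of a compact metric space $X$, and let $\Aut(X,T)$ be its centralizer in the homeomorphism group of $X$. Many questions about $(X,T)$ become easier when $T$ may be replaced by a power. Hartman, Kra and Schmieding \cite{HKS} built this freedom into the \textit{stabilized automorphism group}
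$$\Aut^{(\infty)}(X,T)=\bigcup_{n\geq 1}\Aut(X,T^n).$$
Its structure, and the information it retains, have been studied for shifts of finite type \cite{HKS,Sch}, for odometers and Toeplitz subshifts by Jones-Baro \cite{JB}, and for minimal systems in \cite{EJB}.

Two systems $(X,T)$ and $(Y,S)$ are \textit{eventually conjugate} if $(X,T^n)$ and $(Y,S^n)$ are conjugate for all large $n$. Such systems have isomorphic stabilized automorphism groups. Behind the study of these groups there is therefore an older question: how much is forgotten on passing to powers? For shifts of finite type this is the problem of Williams \cite{W}. The shifts $X_A$ and $X_B$ defined by nonnegative integer matrices are conjugate if and only if $A$ and $B$ are strong shift equivalent over $\Z_+$. When they are mixing, they are eventually conjugate if and only if $A$ and $B$ are shift equivalent over $\Z$, a much more tractable condition. Williams conjectured that the two relations agree. Kim and Roush \cite{KR99} disproved this, using mixing shifts that have no fixed points.

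For positive matrices the conjecture has remained undecided, even when rational entries are allowed. The \textit{positive rational shift equivalence conjecture} (see Boyle's problem list \cite{Bo}) asserts that positive matrices that are shift equivalent over $\Q$ are strong shift equivalent over $\Q_+$. Kim and Roush developed a path method to attack it \cite{KR91,KR92}, and settled the case of a single nonzero eigenvalue. Boyle, Kim and Roush \cite{BKR} extended the method. They proved that matrices on a path of positive shift equivalent real matrices are strong shift equivalent over $\R_+$, and that for positive rational matrices this implies strong shift equivalence over $\Q_+$. What was missing was a way to produce a path in general.

We defer the definitions to Section \ref{sec:prelim}. Our main result, proved in Section \ref{sec:main}, establishes the conjecture.

\begin{theorem}\label{thm:matrix}
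Let $\U\subseteq\R$ be a Dedekind domain containing a unit other than $\pm1$; for instance, $\U$ may be any subfield of $\R$, or $\Z[1/q]$ with $q\geq2$. Let $A$ and $B$ be irreducible matrices over $\U_+$ with positive trace. If $A$ and $B$ are shift equivalent over $\U$, then they are strong shift equivalent over $\U_+$.
\end{theorem}

A more precise statement, which realizes a prescribed shift equivalence, is Theorem \ref{thm:precise}. The main step is to split the states of $B$ until we reach a positive matrix $H$ that is joined to a positive matrix $H_0$, one elementary equivalence away from $A$, by a \emph{line segment} inside the shift equivalence class. Being shift equivalent to $A$ is far from a convex condition. It holds along this segment because we arrange that $H-H_0$ is nilpotent and annihilates $H_0$. Section \ref{sec:small} shows how to travel along such a segment. That section is a version of the path method of \cite{KR91,BKR}; the construction of the segment is the new ingredient.

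In Section \ref{sec:stable} we return to dynamics. If $(X,T^n)$ and $(Y,S^n)$ are conjugate, then so are the products of $X$ and $Y$ with the rotation of $\Z/n\Z$, and hence their products with any odometer that factors onto this rotation. The odometer supplies a periodic clock, and the price is the loss of mixing. Theorem \ref{thm:matrix} shows that for shifts of finite type with a fixed point, a full shift can replace the odometer. Write $\Sigma_N$ for the full shift on $N$ symbols.

\begin{theorem}\label{thm:stable}
Let $A$ and $B$ be primitive integer matrices with positive trace, and let $q\geq2$. The following are equivalent:
\begin{enumerate}[(i)]
\item $A$ and $B$ are shift equivalent over $\Z[1/q]$;
\item $X_A\times\Sigma_{q^k}$ and $X_B\times\Sigma_{q^k}$ are conjugate for some $k$;
\item $X_A\times\Sigma_{q^k}$ and $X_B\times\Sigma_{q^k}$ are conjugate for all large $k$.
\end{enumerate}
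In particular, if $X_A$ and $X_B$ are eventually conjugate, then \textup{(iii)} holds for every $q\geq2$.
\end{theorem}

Letting $q$ vary gives a complete and computable invariant.

\begin{corollary}\label{cor:jordan}
Let $A$ and $B$ be primitive integer matrices with positive trace. Then $X_A\times\Sigma_N$ and $X_B\times\Sigma_N$ are conjugate for some $N$ if and only if $A$ and $B$ have the same Jordan form away from zero. In particular, this relation is decidable.
\end{corollary}

Finally, we give an application to automorphism groups. An automorphism of the dimension triple of $A$ need not be induced by an automorphism of $X_A$ \cite{KRW}, but it is always induced by an element of the stabilized automorphism group \cite{BLR}. Here too a full shift can replace the passage to powers.

\begin{theorem}\label{thm:dim}
Let $A$ be a primitive integer matrix with positive trace, let $\Phi$ be an automorphism of its dimension triple, and let $q\geq2$. For all large $k$, the extension of $\Phi$ to the dimension group of $X_A\times\Sigma_{q^k}$ is induced by an automorphism of $X_A\times\Sigma_{q^k}$.
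\end{theorem}

\section{Preliminaries}\label{sec:prelim}

\subsection{Background}
Our reference for this subsection is \cite[Chapter 7]{LM}. A matrix or vector is \textit{positive}, written $M>0$, if all its entries are positive. We write $\|M\|$ for the largest absolute value of an entry, $e_i$ for the standard basis columns, and $e_{ij}$ for the matrix units. A square nonnegative matrix is \textit{irreducible} if its graph is strongly connected, and \textit{primitive} if some power of it is positive. An irreducible matrix with positive trace is primitive.

Let $\mathcal S\subseteq\R$ be a semiring and let $A,B$ be square matrices over $\mathcal S$, possibly of different sizes. An \textit{elementary equivalence} from $A$ to $B$ is a pair $(R,S)$ of matrices over $\mathcal S$ with $A=RS$ and $B=SR$. A \textit{strong shift equivalence} is a finite chain $(R_1,S_1),\dots,(R_r,S_r)$ of elementary equivalences. A \textit{shift equivalence} of lag $\ell\geq1$ is a pair $(R,S)$ over $\mathcal S$ with
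$$AR=RB,\qquad SA=BS,\qquad RS=A^\ell,\qquad SR=B^\ell.$$
A chain of length $r$ gives the shift equivalence $(R_1\cdots R_r,\;S_r\cdots S_1)$ of lag $r$. Shift equivalent matrices have the same nonzero eigenvalues. Two rational matrices are shift equivalent over $\Q$ if and only if they have the same \textit{Jordan form away from zero}, that is, their Jordan forms agree after the nilpotent blocks are deleted.

A square matrix $A$ over $\Z_+$ is the adjacency matrix of a graph, and $X_A$ is the shift on the bi-infinite edge paths of this graph. If $A$ is primitive, then $X_A$ is mixing, and $X_A$ has a fixed point exactly when $A$ has positive trace. We have $X_{NA}\cong X_A\times\Sigma_N$.

\begin{theorem}[Williams; Kim and Roush; see \cite{LM}]\label{thm:williams}
The shifts $X_A$ and $X_B$ are conjugate if and only if $A$ and $B$ are strong shift equivalent over $\Z_+$. If $A$ and $B$ are primitive, then $X_A$ and $X_B$ are eventually conjugate if and only if $A$ and $B$ are shift equivalent over $\Z$.
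\end{theorem}

\subsection{The dimension representation}\label{sub:dim}
Let $A$ be an $m\times m$ matrix over $\Z_+$. Its \textit{dimension group} $\Delta_A$ consists of the rows $x\in\Q^mA^m$ such that $xA^j$ is integral for some $j\geq0$. The \textit{dimension triple} consists of $\Delta_A$, the cone of those $x$ for which some $xA^j$ is nonnegative, and the automorphism $x\mapsto xA$. The \textit{dimension representation} is a homomorphism from $\Aut(X_A)$ to the automorphism group of this triple. We use two standard facts (see \cite[Section 7.5]{LM} and \cite{BLR,KRW}).
\begin{enumerate}[(D1)]
\item Every automorphism of the triple has the form $x\mapsto xRA^{-c}$, where $c\in\Z$ and $(R,S)$ is a shift equivalence over $\Z_+$ from $A$ to itself.
\item If $(R_1,S_1),\dots,(R_r,S_r)$ is a strong shift equivalence over $\Z_+$ from $A$ to itself, then $x\mapsto xR_1\cdots R_r$ is in the image of the dimension representation.
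\end{enumerate}

\subsection{Marked matrices}
From now on $\U$ is a ring as in Theorem \ref{thm:matrix}, and $\U_+=\U\cap[0,\infty)$. Fix a unit $\tau$ of $\U$ with $0<\tau<1$. Its powers are arbitrarily small positive units, so $\U$ is dense in $\R$. Until Section \ref{sec:stable}, all matrices and vectors have entries in $\U$ unless stated otherwise.

We say that a shift equivalence $(R,S)$ from $A$ to $B$ is \textit{realized} if there are a strong shift equivalence $(R_1,S_1),\dots,(R_r,S_r)$ over $\U_+$ from $A$ to $B$ and integers $i,j\geq0$ such that
\begin{equation}\label{eq:realized}
S_r\cdots S_1A^i=SA^j.
\end{equation}
If the lag of $(R,S)$ is $\ell$, then multiplying \eqref{eq:realized} by $R$ on the left and by $R_1\cdots R_r$ on the right gives
\begin{equation}\label{eq:realizedR}
RB^{i+r}=R_1\cdots R_rB^{\ell+j}.
\end{equation}

The following bookkeeping keeps track of \eqref{eq:realized}. Fix a square matrix $A$ over $\U_+$. A \textit{marked matrix} is a pair $(M,V)$ where $M$ is a square matrix over $\U_+$ and $MV=VA$. We say that $(M,V)$ and $(M',V')$ are \textit{linked} if there are $R,S$ over $\U_+$ and $i,j\geq0$ with
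$$M=RS,\qquad M'=SR,\qquad SVA^i=V'A^j.$$
This relation is symmetric, because $RV'A^j=MVA^i=VA^{i+1}$. Let $\approx$ be the equivalence relation it generates. By composing links, we see that a shift equivalence $(R,S)$ from $A$ to $B$ is realized whenever $(A,I)\approx(B,S)$.

\subsection{Reduction to positive matrices}
The next two lemmas are known; the second goes back to Kim and Roush (see \cite{BKR}). We prove them in the form we need.

\begin{lemma}\label{lem:posSE}
Let $(R,S)$ be a shift equivalence over $\U$ between primitive matrices $A$ and $B$. For large $k$ and a suitable common sign, $(\pm A^kR,\pm SA^k)$ is a shift equivalence consisting of positive matrices. If $R$ and $S$ are nonnegative, the sign is $+$.
\end{lemma}
\begin{proof}
The matrices $A$ and $B$ have the same Perron eigenvalue $\lambda$. By the Perron--Frobenius theorem, $\lambda^{-k}A^k\to vu$, where $v$ and $u$ are positive real right and left eigenvectors of $A$ with $uv=1$. We have $(uR)(Sv)=\lambda^\ell>0$, where $\ell$ is the lag. So $uR$ and $Sv$ are left and right eigenvectors of $B$ for $\lambda$, and they are both positive or both negative. The claim follows, since $\lambda^{-k}A^kR\to v(uR)$ and $\lambda^{-k}SA^k\to(Sv)u$.
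\end{proof}

\begin{lemma}\label{lem:posmat}
An irreducible matrix $M$ over $\U_+$ with positive trace is strong shift equivalent over $\U_+$ to a positive matrix.
\end{lemma}
\begin{proof}
Suppose $i\neq j$ and column $j$ of $M$ is positive wherever column $i$ is. For small $\eps>0$ in $\U$ and $E=I+\eps e_{ij}$, the matrix $ME^{-1}$ is nonnegative and has the same support as $M$. So $M=(ME^{-1})E$ is elementarily equivalent to $EME^{-1}$. This \textit{row move} destroys no positive entry, and it makes row $i$ positive wherever row $j$ is. Transposing gives a \textit{column move}: if row $j$ is positive wherever row $i$ is, we can make column $i$ positive wherever column $j$ is.

We first produce a positive row. Say $M_{11}>0$ and row $1$ is not positive. By irreducibility there are $j,k$ with $M_{1j}>0$, $M_{jk}>0$ and $M_{1k}=0$; note that $j\neq1$. Obtain $F$ from $M$ by adjoining a column, with index $0$, equal to $\tau M_{11}e_1$, and subtracting it from column $1$. Obtain $D$ from $I$ by adjoining a row, with index $0$, equal to row $1$. Then $FD=M$. The matrix $DF$ is irreducible, its $(0,0)$ entry is positive, and its row $0$ has as many zeros as row $1$ of $M$. Its column $0$ is supported on $\{0,1\}$, where its column $j$ is positive. A row move with $i=0$ therefore makes the $(0,k)$ entry positive. Repeating, with $0$ in the role of $1$, we reach a matrix with a positive row.

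If row $j$ is positive, then column moves for all $i\neq j$ make row $h$ positive for every $h$ with $M_{hj}>0$. By irreducibility, repeating this makes every row positive.
\end{proof}

\section{Small perturbations of a positive matrix}\label{sec:small}

The goal of this section is Proposition \ref{prop:segment}, which lets us cross a segment of positive matrices in a suitable nilpotent direction. For $\U=\R$ or $\Q$, and without markings, it follows from the results of \cite{BKR} quoted in the introduction. We give a direct proof that works over $\U$ and respects markings.

For $0<\mu\leq1$, call a matrix \textit{$\mu$-bounded} if all its entries lie in $[\mu,1/\mu]$.

\begin{lemma}\label{lem:sim}
Given $n$ and $\mu$, there is $\eps>0$ with the following property. If $(M,V)$ is marked, $M$ is $n\times n$ and $\mu$-bounded, and $G\in\GL_n(\U)$ satisfies $\|G-I\|\leq\eps$, then $G^{-1}MG>0$ and $(M,V)\approx(G^{-1}MG,G^{-1}V)$.
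\end{lemma}
\begin{proof}
Let $E$ be the product, in some order, of the matrices $I+\delta e_{ij}$ with $i\neq j$. Here $\delta>0$ is an element of $\U$ so small that $E^{-1}M$ has entries at least $\mu/2$ for every $\mu$-bounded $M$. Then $E>0$ and $E\in\GL_n(\U)$. For $\eps$ small, $R=G^{-1}E$ and $S=E^{-1}MG$ are positive. We have
$$RS=G^{-1}MG,\qquad SR=E^{-1}ME,\qquad S\,G^{-1}V=E^{-1}VA.$$
So $(G^{-1}MG,G^{-1}V)$ is linked to $(E^{-1}ME,E^{-1}V)$. Taking $G=I$, so is $(M,V)$.
\end{proof}

Next we adjoin a new coordinate. The resulting matrix has a zero row, but it becomes positive in a suitable basis. Define $W\in\GL_{n+1}(\U)$ by
$$W=I_{n-1}\oplus\begin{pmatrix}\tau&1-\tau\\1&-1\end{pmatrix},\qquad\text{so that}\qquad W^{-1}=I_{n-1}\oplus\begin{pmatrix}1&1-\tau\\1&-\tau\end{pmatrix}.$$
For a square matrix $L$ of size $n+1$, write $L^\sharp=W^{-1}LW$. For a matrix $V$ with $n$ rows, write $V^\sharp=W^{-1}\binom{V}{0}$. Set $c=\frac12\min(\tau,1-\tau)$.

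\begin{lemma}\label{lem:ext}
Let $(M,V)$ be marked, with $M$ of size $n$ and $\mu$-bounded, and let $x$ be a column with $\|x\|\leq c\mu$. Put $L=\left(\begin{smallmatrix}M&x\\0&0\end{smallmatrix}\right)$. Then $L^\sharp$ is $c\mu$-bounded and $(M,V)\approx(L^\sharp,V^\sharp)$.
\end{lemma}
\begin{proof}
Let $D=W^{-1}\binom{I}{0}$ and $F=(M\;\;x)\,W$. Then $FD=M$, $DF=L^\sharp$ and $DV=V^\sharp$. The matrix $D$ is the identity with its last row repeated. The matrix $F$ is obtained from $M$ by replacing its last column $b$ with the two columns $\tau b+x$ and $(1-\tau)b-x$. So $F$ and $DF$ are $c\mu$-bounded, and $(F,D)$ is the required link.
\end{proof}

\begin{lemma}\label{lem:rankone}
Given $n$, $\mu$ and $\ell\geq0$, there is $\eps>0$ with the following property. Let $(M,V)$ be marked, with $M$ of size $n$ and $\mu$-bounded. Let $x$ be a column and $y$ a row such that $\|x\|\|y\|\leq\eps$ and
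$$yV=0,\qquad yM^\ell=0,\qquad yM^kx=0\quad\text{for all }k\geq0.$$
Then $M+xy>0$ and $(M,V)\approx(M+xy,V)$.
\end{lemma}
\begin{proof}
We use induction on $\ell$, for all $n$ and $\mu$ at once. If $\ell=0$ then $y=0$, so assume $\ell\geq1$ and $x\neq0$. Multiplying $x$ by a power of $\tau$, and $y$ by its inverse, we may assume that $\tau c\mu/2<\|x\|\leq c\mu/2$. Then $\|y\|\leq2\eps/(\tau c\mu)$. Below, ``small'' means small in terms of $n$, $\mu$ and $\ell$ only. Consider
$$L_0=\begin{pmatrix}M&x\\0&0\end{pmatrix},\qquad L_1=\begin{pmatrix}M&x\\yM&0\end{pmatrix},\qquad L_2=\begin{pmatrix}M+xy&x\\0&0\end{pmatrix}.$$
We show that for $\eps$ small,
\begin{equation}\label{eq:four}
(M,V)\approx(L_0^\sharp,V^\sharp)\approx(L_1^\sharp,V^\sharp)\approx(L_2^\sharp,V^\sharp)\approx(M+xy,V).
\end{equation}
For $\eps$ small, $M+xy$ is $(\mu/2)$-bounded, and it is marked by $V$ because $yV=0$. So the first and last equivalences follow from Lemma \ref{lem:ext}, which also shows that $L_0^\sharp$ is $c\mu$-bounded.

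For the second equivalence, write $L_1=L_0+e_{n+1}y'$ with $y'=(yM\;\;0)$. Since $yM^kx=0$ for all $k$, we have $y'L_0^k=(yM^{k+1}\;\;0)$ for all $k\geq0$. Hence
$$y'L_0^{\ell-1}=0,\qquad y'L_0^ke_{n+1}=0\ \ (k\geq0),\qquad y'\binom{V}{0}=yMV=yVA=0.$$
For $\eps$ small, the induction hypothesis thus applies to $(L_0^\sharp,V^\sharp)$, the column $W^{-1}e_{n+1}$ and the row $y'W$. This gives the second equivalence.

For the third, let $G=\left(\begin{smallmatrix}I&0\\y&1\end{smallmatrix}\right)$. Using $yx=0$ and $yV=0$, we compute
$$G^{-1}L_1G=\begin{pmatrix}I&0\\-y&1\end{pmatrix}\begin{pmatrix}M+xy&x\\yM&0\end{pmatrix}=L_2,\qquad G^{-1}\binom{V}{0}=\binom{V}{0}.$$
For $\eps$ small, $L_1^\sharp$ is $(c\mu/2)$-bounded and $G^\sharp$ is as close to $I$ as we wish. So Lemma \ref{lem:sim} applies, and \eqref{eq:four} is proved.
\end{proof}

\begin{proposition}\label{prop:segment}
Let $(M_0,V)$ and $(M_1,V)$ be marked matrices with $M_0$ and $M_1$ positive. Suppose that $Y=M_1-M_0$ is nilpotent and $YM_0=0$. Then $(M_0,V)\approx(M_1,V)$.
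\end{proposition}
\begin{proof}
Let $n$ be the size of $M_0$. Since $M_0V=VA=M_1V$, we have $YV=0$. Let $K_j$ be the kernel of $Y^j$ on the module $\U^n$ of columns. Then $K_n=\U^n$, and the columns of $M_0$ and of $V$ lie in $K_1$. Each $K_{j+1}/K_j$ is finitely generated and torsion free, hence projective, as $\U$ is a Dedekind domain. Choose complements $K_{j+1}=K_j\oplus P_j$, so that
$$\U^n=K_1\oplus P_1\oplus\dots\oplus P_{n-1},$$
and let $\pi_j$ be the projection onto $P_j$.

For a pair $\alpha=(j,i)$ with $1\leq j<n$ and $1\leq i\leq n$, write $|\alpha|=j$. Let $x_\alpha$ be column $i$ of $Y\pi_j$, and let $y_\alpha$ be row $i$ of $\pi_j$. Since $Y=\sum_j(Y\pi_j)\pi_j$, we have $Y=\sum_\alpha x_\alpha y_\alpha$. Moreover $x_\alpha\in K_{|\alpha|}$, while $y_\alpha$ vanishes on $K_{|\alpha|}$. Therefore
\begin{equation}\label{eq:tri}
y_\alpha M_0=0,\qquad y_\alpha V=0,\qquad y_\alpha x_\beta=0\quad\text{whenever }|\beta|\leq|\alpha|.
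\end{equation}

For a tuple $s=(s_\alpha)$ of elements of $\U$, put $M(s)=M_0+\sum_\alpha s_\alpha x_\alpha y_\alpha$. Then $M(s)V=VA$. By \eqref{eq:tri} and induction on $k$, the row $y_\alpha M(s)^k$ is a linear combination of rows $y_\beta$ with $|\beta|\geq|\alpha|+k$. Hence
\begin{equation}\label{eq:hyp}
y_\alpha M(s)^n=0,\qquad y_\alpha M(s)^kx_\alpha=0\quad\text{for all }k\geq0.
\end{equation}

Choose $\mu$ so that $M_0$ and $M_1$ are $2\mu$-bounded. Then so is every matrix on the segment between them. Choose $0=\theta_0<\theta_1<\dots<\theta_r=1$ in $\U$ with small mesh. We pass from $M_0+\theta_hY$ to $M_0+\theta_{h+1}Y$ by changing the coordinates of $s$ from $\theta_h$ to $\theta_{h+1}$ one at a time. If the mesh is small enough, all the matrices $M(s)$ that occur are $\mu$-bounded. Each step adds a matrix $(\theta_{h+1}-\theta_h)x_\alpha y_\alpha$. By \eqref{eq:tri} and \eqref{eq:hyp}, Lemma \ref{lem:rankone} with $\ell=n$ applies to every step once the mesh is small enough.
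\end{proof}

\section{Strong shift equivalence of positive matrices}\label{sec:main}

In this section we construct the segment and prove Theorem \ref{thm:matrix}. Until Theorem \ref{thm:precise}, the reference matrix $A$ is positive.

Call a marked matrix $(H,V)$ \textit{admissible} if $H$ and $V$ are positive and $H^p=VP$ for some $p\geq1$ and some matrix $P$. We associate to it the cone
$$\C(V)=\{xV: x\text{ is a positive row over }\U\}.$$
The equation $HV=VA$ says that $A$ maps this cone into itself, and that $H$ expresses the images of its generators, the rows of $V$. The following lemma shows that a state splitting can enlarge the cone so that it absorbs any positive preimage. Splitting states with the guidance of an eigenvector is a familiar device (see \cite[Chapter 5]{LM}); here the guide is $V$.

\begin{lemma}\label{lem:absorb}
Let $(H,V)$ be admissible, and let $z$ be a positive row with $zA\in\C(V)$. Then there is an admissible $(H',V')\approx(H,V)$ such that $\C(V)\cup\{z\}\subseteq\C(V')$.
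\end{lemma}
\begin{proof}
Let $n$ be the size of $H$, and write $zA=xV$ with $x>0$. Let $\one$ be the row of $n$ ones. Choose $\eta>0$ in $\U$ so small that
$$z'=z-\eta\one V\qquad\text{and}\qquad x'=x-\eta\one H$$
are positive. Since $HV=VA$, we have $z'A=x'V$.

Let $h$ and $v$ be the last rows of $H$ and $V$, so that $hV=vA$. Choose a positive unit $\eps$ of $\U$ so small that $h-\eps x'$ and $v-\eps z'$ are positive. Obtain $F$ from $H$ by replacing $h$ with the two rows $h-\eps x'$ and $\eps x'$. Obtain $V'$ from $V$ by replacing $v$ with the two rows $v-\eps z'$ and $\eps z'$. Let $D$ be the $n\times n$ identity with its last column repeated. Then $F$ and $V'$ are positive, and
$$DF=H,\qquad DV'=V,\qquad FV=V'A.$$

Put $H'=FD$. It is positive, and $H'V'=FV=V'A$. So $(H',V')$ is a marked matrix, and $(D,F)$ links $(H,V)$ to it. If $H^p=VP$, then
$$(H')^{p+1}=FH^pD=FVPD=V'(APD),$$
so $(H',V')$ is admissible.

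If $w$ is a positive row, then so is $wD$, and $wV=(wD)V'$. Hence $\C(V)\subseteq\C(V')$. Finally, $\eps z'$ is the last row of $V'$, so
$$z=z'+\eta\one V=\big(\eps^{-1}e_{n+1}^{\mathsf T}+\eta\one D\big)V'\in\C(V').\qedhere$$
\end{proof}

\begin{proposition}\label{prop:positive}
Let $(R,S)$ be a shift equivalence from $A$ to $B$, with $A,B,R,S$ all positive. Then $(A,I)\approx(B,S)$.
\end{proposition}
\begin{proof}
Let $\ell$ be the lag. The pair $(B,S)$ is admissible, because $BS=SA$ and $B^\ell=SR$. Since $A^\ell=RS$ and $R>0$, the rows of $A^\ell$ lie in $\C(S)$.

Suppose that $(H,V)$ is admissible and that $\C(V)$ contains the rows of $A^{k+1}$, where $k\geq1$. Each row $z$ of $A^k$ is positive and satisfies $zA\in\C(V)$. Applying Lemma \ref{lem:absorb} to these rows in turn, we get an equivalent admissible pair whose cone contains the rows of $A^k$. Descending from $A^\ell$ to $A$, we obtain an admissible pair
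$$(H,V)\approx(B,S)$$
such that $\C(V)$ contains the rows of $A$. That is, $A=TV$ for a positive matrix $T$.

Put $H_0=VT$. Then $H_0>0$ and $H_0V=VA$, and $(T,V)$ links $(A,I)$ to $(H_0,V)$. It remains to show that $(H_0,V)\approx(H,V)$. Let $Y=H-H_0$. Then $YV=VA-VA=0$, and so
$$YH_0=YVT=0.$$
It follows that $Y^kH=Y^{k+1}$ for all $k\geq1$, and hence that $YH^k=Y^{k+1}$. Writing $H^p=VP$, we get
$$Y^{p+1}=YH^p=YVP=0.$$
Thus $Y$ is nilpotent, and Proposition \ref{prop:segment} gives $(H_0,V)\approx(H,V)$.
\end{proof}

\begin{remark}
The identity $YH_0=0$ gives $I-t(H_0+\theta Y)=(I-t\theta Y)(I-tH_0)$, and the first factor has determinant $1$. This shows directly why the nonzero spectrum is constant along the segment. The nilpotent matrices do not form a convex set, but they are star-shaped about zero. The purpose of Lemma \ref{lem:absorb} is to put one end of the segment at the center of the star.
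\end{remark}

\begin{theorem}\label{thm:precise}
Let $A$ and $B$ be irreducible matrices over $\U_+$ with positive trace. Every shift equivalence $(R,S)$ over $\U_+$ from $A$ to $B$ is realized.
\end{theorem}
\begin{proof}
Suppose first that $A$ and $B$ are positive. By Lemma \ref{lem:posSE} and Proposition \ref{prop:positive}, the shift equivalence $(A^kR,SA^k)$ is realized for large $k$. By \eqref{eq:realized}, so is $(R,S)$.

In general, Lemma \ref{lem:posmat} gives chains over $\U_+$ from $A$ to a positive matrix $\tilde A$ and from $B$ to a positive matrix $\tilde B$. Let $(R',S')$ and $(R'',S'')$ be the resulting shift equivalences, of lags $a$ and $b$. Then $(S'RR'',\,S''SR')$ is a shift equivalence over $\U_+$ from $\tilde A$ to $\tilde B$. By the first case, there is a chain from $\tilde A$ to $\tilde B$ whose product $\tilde S$ of second components satisfies $\tilde S\tilde A^i=S''SR'\tilde A^j$ for some $i,j\geq0$.

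Follow the chains from $A$ to $\tilde A$ to $\tilde B$, and then return to $B$ along the reversed chain. The product of the second components is $R''\tilde SS'$, and
$$R''\tilde SS'A^i=R''\tilde S\tilde A^iS'=R''S''SR'S'A^j=B^bSA^{a+j}=SA^{a+b+j}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:matrix}]
By Lemma \ref{lem:posSE}, the matrices $A$ and $B$ are shift equivalent over $\U_+$. Now apply Theorem \ref{thm:precise}.
\end{proof}

\section{Stabilization by full shifts}\label{sec:stable}

We now take $\U=\Z[1/q]$ and clear denominators.

\subsection{Conjugacies and automorphisms}
Let $(R_1,S_1),\dots,(R_r,S_r)$ be a strong shift equivalence over $\Z[1/q]_+$ from $A$ to $B$. Choose $s\geq1$ such that all the matrices $q^sR_i$ and $q^sS_i$ are integral. For every $k\geq2s$, the pairs
\begin{equation}\label{eq:clear}
(q^{k-s}R_i,\;q^sS_i),\qquad i=1,\dots,r,
\end{equation}
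form a strong shift equivalence over $\Z_+$ from $q^kA$ to $q^kB$.

\begin{proof}[Proof of Theorem \ref{thm:stable}]
If (i) holds, then Theorem \ref{thm:matrix} provides a chain over $\Z[1/q]_+$, and (iii) follows from \eqref{eq:clear} and Theorem \ref{thm:williams}. Clearly (iii) implies (ii). If (ii) holds, there is a shift equivalence $(R,S)$ over $\Z$ from $q^kA$ to $q^kB$, say of lag $\ell$. Then $(R,q^{-k\ell}S)$ is a shift equivalence over $\Z[1/q]$ from $A$ to $B$. The last assertion follows from Theorem \ref{thm:williams}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:jordan}]
A shift equivalence over $\Q$ is defined over $\Z[1/q]$ for some $q\geq2$. So by Theorem \ref{thm:stable}, the products are conjugate for some $N$ exactly when $A$ and $B$ are shift equivalent over $\Q$. This means that $A$ and $B$ have the same Jordan form away from zero, which is decided by computing rational canonical forms.
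\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
For $k\geq1$, the dimension group of $q^kA$ is $\Delta_A[1/q]$, to which $\Phi$ extends uniquely. By (D1), we can write $\Phi(x)=xRA^{-c}$ for a shift equivalence $(R,S)$ over $\Z_+$ from $A$ to itself. Theorem \ref{thm:precise} realizes it by a chain $(R_i,S_i)$ over $\Z[1/q]_+$. By \eqref{eq:realizedR}, there is $e\in\Z$ such that $xR_1\cdots R_r=\Phi(x)A^e$ on the dimension group.

For $k\geq2s$, apply (D2) to the chain \eqref{eq:clear}. We find that the map
$$x\mapsto q^{r(k-s)}\Phi(x)A^e$$
is in the image of the dimension representation of $X_{q^kA}$. The maps $x\mapsto xA$ and $x\mapsto qx$ are also in this image, by (D2) applied to the elementary equivalences $(A,q^kI)$ and $(qI,q^{k-1}A)$. The image is a group, so it contains $\Phi$.
\end{proof}

\subsection{Limitations}
In Corollary \ref{cor:jordan}, the choice of the full shift matters.

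\begin{example}
Let
$$A=\begin{pmatrix}4&1\\1&0\end{pmatrix},\qquad B=\begin{pmatrix}3&2\\2&1\end{pmatrix},\qquad R=\begin{pmatrix}3&2\\1&0\end{pmatrix}.$$
Then $AR=RB$ and $\det R=-2$. So $X_A\times\Sigma_{2^k}$ and $X_B\times\Sigma_{2^k}$ are conjugate for all large $k$. On the other hand, $A$ and $B$ have determinant $-1$, so a shift equivalence over $\Z[1/N]$ would make them similar over that ring. This is impossible for odd $N$, since $B\equiv I$ and $A\not\equiv I$ modulo $2$. Hence the products with $\Sigma_N$ are not conjugate for any odd $N$.
\end{example}

When $A$ and $B$ are shift equivalent over $\Z$ and have positive trace, we do not decide whether the full shift can be omitted. Our argument crosses the segment in small steps, and so it needs small elements of $\U$. In particular, it does not settle Williams' problem for positive integer matrices. We also do not treat matrices of trace zero, such as those in the counterexample of \cite{KR99}, because they are not shift equivalent to positive matrices. Finally, our proof uses the Dedekind hypothesis to triangularize a nilpotent matrix. Over a general ring, shift equivalence need not imply strong shift equivalence even when signs are ignored \cite{BS}.

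\end{document}
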